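# A Bonnafé–Rouquier theorem for $p$-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbf G$ be a connected reductive group over a non-archimedean local field of residue characteristic $p$, and let $\ell\neq p$. Suppose an unramified twisted Levi subgroup contains the stabilizer of a given inertial parameter. We prove that the depth-zero $\overline{\mathbb Z}_\ell$-representations with that parameter form a category equivalent to a product of such categories for forms of the Levi subgroup. There is no further hypothesis on $\mathbf G$, $p$ or $\ell$. For inner forms of unramified groups, every parameter with Levi centralizer is thereby reduced to the unipotent case, as Dat proved for $\mathrm{GL}_n$. The main tool is a normalized family of geometric intertwining operators.

## 1. Introduction

### 1.1 The problem and previous results

Consider the $\ell$-blocks of a finite reductive group attached to a semisimple element $s$ of the dual group. Bonnafé and Rouquier [BR] proved that they are Morita equivalent to the corresponding blocks of any Levi subgroup whose dual contains the centralizer of $s$. Extensions for finite groups appear in [BDR, Et].

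Dat [Da1] predicted analogous equivalences for $p$-adic groups, governed by centralizers of inertial Langlands parameters. Over $\mathbb C$, many cases follow from Hecke algebra computations such as [Mo, Ro]. That method is not available for integral or modular coefficients. For those, the best results I know are the following.

- Dat [Da2] proved that every depth-zero $\overline{\mathbb Z}_\ell$-block of $\mathrm{GL}_n$ is equivalent to the unipotent block of a product of general linear groups.
- For $\mathrm{GL}_m(D)$, Chinello [Ch] reduced all modular blocks to depth zero. Drevon and Sécherre [DS] reduced the supercuspidal blocks of the finite-length category to principal blocks.
- For general groups, Lanard and Dat–Lanard [La1, DaL] decomposed the depth-zero category by parameters. Lanard [La2] described the factors by coefficient systems, and stated the hope of extending Dat's equivalences.
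- Dat and Fintzen [DF] reduced all blocks of tame groups to depth zero when $p$ does not divide the order of the Weyl group. They continue to the unipotent case for $\mathrm{GL}_n$, using [Da2].

Related endoscopic equivalences for Hecke categories are proved in [DLYZ, Sa]. Here we prove the analogue of [BR] for all reductive $p$-adic groups.

### 1.2 Results

Let $K$ be a non-archimedean local field with residue field $\mathbb F_q$ of characteristic $p$. Let $\breve K$ be its completed maximal unramified extension, with Frobenius $F$. For a connected reductive $K$-group $\mathbf G$, write $G=\mathbf G(K)$ and $\breve G=\mathbf G(\breve K)$. Fix a prime $\ell\ne p$, put $\mathcal O=\overline{\mathbb Z}_\ell$, and let $\Lambda$ be any commutative $\mathcal O$-algebra.

A *label* is a pair $(\mathbf S,s)$, where $\mathbf S$ is a maximal split torus of $\mathbf G_{\breve K}$ and $s:X_*(\mathbf S)\to\overline{\mathbb F}_\ell^\times$ is a character of order prime to $p$. Put
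$$F(\mathbf S,s)=({}^F\mathbf S,s'),\qquad s'({}^F\lambda)^q=s(\lambda).$$
A *parameter* is an $F$-stable $\breve G$-orbit of labels. If $\mathbf G$ splits over $\breve K$, then $s$ is a semisimple element of the dual group $\hat G(\overline{\mathbb F}_\ell)$, and these are the usual tame inertial parameters modulo $\ell$.

The category of smooth depth-zero representations decomposes as
$$\operatorname{Rep}^0_\Lambda(G)=\prod_\phi \operatorname{Rep}^\phi_\Lambda(G)$$
(see §3.1). The factor $\operatorname{Rep}^1_\Lambda(G)$, with $s=1$, is the *unipotent* category.

Let $\mathbf M\subset\mathbf G$ be a $K$-subgroup that becomes a Levi factor of a parabolic subgroup $\mathbf P\subset \mathbf G_{\breve K}$. Let $\psi$ be a parameter for $\mathbf M$, and put $\phi=\breve G\psi$. Assume:

$(*)$ *The stabilizer in $\breve G$ of a label in $\psi$ is contained in $\breve M$.*

If $\mathbf G$ splits over $\breve K$, this says $C_{\hat G}(s)\subset\hat M$.

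For $\mu=g\breve M\in\breve G/\breve M$, let $\mathbf M_\mu,\mathbf P_\mu,\psi_\mu$ be the $g$-conjugates of $\mathbf M,\mathbf P,\psi$. If $\mu$ lies in $\mathcal M=(\breve G/\breve M)^F$, then $\mathbf M_\mu$ is defined over $K$ and $\psi_\mu$ is a parameter for it. Since $\mathcal M=(\mathbf G/\mathbf M)(K)$, we have
$$G\backslash\mathcal M=\ker\big(H^1(K,\mathbf M)\to H^1(K,\mathbf G)\big).$$

**Theorem A.** *Under $(*)$ there is a $\Lambda$-linear equivalence*
$$\operatorname{Rep}^\phi_\Lambda(G)\ \simeq\prod_{\mu\in G\backslash\mathcal M}\operatorname{Rep}^{\psi_\mu}_\Lambda(M_\mu).$$
*On invariants under pro-$p$ radicals of parahoric subgroups, it is given by the Bonnafé–Rouquier functors of the reductive quotients.*

Call a parameter *quasi-isolated* if the stabilizer of a label in it lies in no proper Levi subgroup over $\breve K$.

**Corollary B.** *Suppose $\operatorname{Rep}^\phi_\Lambda(G)\neq0$.*

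1. *This category is equivalent to a product of categories $\operatorname{Rep}^{\psi_i}_\Lambda(M_i)$, with $\mathbf M_i$ twisted Levi subgroups and $\psi_i$ quasi-isolated.*
2. *If $\mathbf G$ splits over $\breve K$ and $C_{\hat G}(s)$ is a Levi subgroup, it is equivalent to a product of unipotent categories $\operatorname{Rep}^1_\Lambda(M_i)$ with $\hat M_i=C_{\hat G}(s)$.*

Part 2 applies to every parameter of an inner form of $\mathrm{GL}_n$, of $\mathrm{PGL}_n$, or of an unramified unitary group. Under the hypotheses of [DF], part 1 extends to representations of arbitrary depth.

**Corollary C.** *Let $D$ be a central division algebra over $K$. Every block of $\operatorname{Rep}_{\overline{\mathbb F}_\ell}(\mathrm{GL}_m(D))$, of any depth, is equivalent to a block of the unipotent category of a product $\prod_i\mathrm{GL}_{m_i}(D_i)$. Here the $D_i$ are division algebras over finite extensions of $K$.*

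I do not reduce quasi-isolated parameters further. Nor do I prove compatibility with Langlands transfer, which is part of Dat's prediction.

### 1.3 Method

A related normalization problem arises in Kaletha's construction of supercuspidal $L$-packets [Ka, §§2–3]. He treats Deligne–Lusztig induction as an analogue of parabolic induction. Its intertwining operators, taken from [BDR], restrict a cohomology class to a closed subvariety and then integrate along fibres. The passage to $p$-adic groups requires a family of these operators that is equivariant and *normalized*, meaning that they compose without a cocycle. Kaletha proves that such a family exists for a torus at one vertex of the building.

We need a similar family for a Levi subgroup and its whole building. We construct the operators by the same recipe, but on smaller varieties, where base change makes the normalization automatic. The work then lies in proving that they are invertible. Gluing them by coefficient systems follows Dat's strategy [Da2].

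## 2. Intertwining operators over finite fields

In this section plain letters denote algebraic groups over $\overline{\mathbb F}_q$, and $G$ is connected reductive with Frobenius endomorphism $F$. Fix an isomorphism $(\mathbb Q/\mathbb Z)_{p'}\cong\overline{\mathbb F}_q^\times$. It trivializes Tate twists and identifies $T^F$ with $X_*(T)/(F-1)X_*(T)$ for each $F$-stable torus $T$.

For an $F$-stable unipotent group $V$, write $N^V$ and $N_V$ for the invariants and coinvariants of $V^F$ on a module $N$. The projection $r:N\to N_V$ restricts to an isomorphism on $N^V$. Unmarked tensor products are over $\mathcal O$.

### 2.1 Results used

A *label* of $G$ is a pair $(T,s)$, with $T$ a maximal torus and $s:X_*(T)\to\overline{\mathbb F}_\ell^\times$ of order prime to $p$. Put $F(T,s)=(FT,s')$, where $s'(F\circ\lambda)=s(\lambda)$. The $F$-fixed labels are then the pairs $(T,\theta)$ with $\theta$ a character of $T^F$ of order prime to $\ell$.

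Each irreducible character of $G^F$ occurs in some $R_T^G\theta$, and determines the $G$-orbit of the label $(T,\theta_{\ell'})$ [DL]. So a $G$-stable set $\Sigma$ of labels defines a central idempotent $e^G_\Sigma$. It lies in $\mathcal OG^F$ [BM].

Let $Q$ be an $F$-stable parabolic subgroup with unipotent radical $V$, and put $L=Q/V$. Let $\Sigma_L$ consist of the images of the labels in $\Sigma$ whose torus lies in $Q$. Compatibility of series with Harish-Chandra induction and restriction says:
$$r:N\to N_V\ \text{ intertwines } e^G_\Sigma \text{ and } e^L_{\Sigma_L}.\tag{1}$$

A *regular datum* $(G,P,M,\Sigma)$ consists of a parabolic subgroup $P=MU$ with $F$-stable Levi factor $M$, and an $M$-stable, $F$-stable set $\Sigma$ of labels of $M$, such that
$$g\in G,\quad g\Sigma\cap\Sigma\ne\emptyset\quad\Longrightarrow\quad g\in M.\tag{R}$$
Put $e=e^M_\Sigma$ and $f=e^G_{G\Sigma}$. Let $\bar e,\bar f$ be their images under $g\mapsto g^{-1}$; these belong to the inverse labels. Define
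$$Y=\{gU: g^{-1}F(g)\in U\cdot FU\},\qquad X=\{gP:g^{-1}F(g)\in P\cdot FP\},$$
and let $d=\dim Y$. The group $G^F\times M^F$ acts on $Y$ by $(g,m)\,yU=gym^{-1}U$. The $M^F$-torsor $Y\to X$ attaches a local system $\mathcal F_N$ on $X$ to each $M^F$-module $N$.

**Theorem 2.1** (Bonnafé–Rouquier [BR, Theorem B′ and §11]; see also [CE, Ch. 10]). *For a regular datum:*

(i) *The module $eH^i_c(Y,\mathcal O)$ vanishes for $i\neq d$. The module $H=eH^d_c(Y,\mathcal O)$ satisfies $H=\bar fH$ and is finitely generated projective over both $\mathcal OG^F$ and $\mathcal OM^F$. The functors*
$$\Theta(\pi)=(H\otimes\pi)^{G^F},\qquad E(N)=(H\otimes N)^{M^F}$$
*give equivalences $\operatorname{Mod}(\Lambda G^Ff)\to\operatorname{Mod}(\Lambda M^Fe)$ and $\operatorname{Mod}(\Lambda M^F\bar e)\to\operatorname{Mod}(\Lambda G^F\bar f)$.*

(ii) *Let $N$ be a finitely generated projective $\overline{\mathbb F}_\ell M^F\bar e$-module, and let $j:X\to G/P$ be the inclusion. Then $j_!\mathcal F_N\to Rj_*\mathcal F_N$ is an isomorphism.*

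The cited theorem treats one rational series with $C_{G^*}(s)\subset M^*$. Condition (R) gives this inclusion. With Lang's theorem it also shows that the rational series in $\Sigma$ correspond bijectively to those in $G\Sigma$, and we have summed over them. Since $H$ is projective on each side, the norm maps identify $\Theta$ and $E$ with the usual tensor functors. In (ii) we have $H^d_c(X,\mathcal F_N)=E(N)$.

We use two further facts.

- **Degree formula** [DM, 12.17]. Over $\overline{\mathbb Q}_\ell$, one has $\dim E(N)=|G^F:M^F|_{p'}\dim N$.
- **Howlett–Lehrer** [HL]. Let $V,V^-$ be the unipotent radicals of opposite $F$-stable parabolic subgroups of a reductive group. If $p$ is invertible in the coefficients, then $r:N^{V^-}\to N_V$ is bijective.

### 2.2 The varieties

Fix a regular datum. Let $Q$ be an $F$-stable parabolic subgroup of $G$ containing a maximal torus of $M$. Choose an $F$-stable maximal torus $T\subset M\cap Q$. Write $Q=LV$ with $T\subset L$, and let $Q^-=LV^-$ be the opposite parabolic. Choose $\lambda\in X_*(T)$ such that
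$$Q=\{g:\lim_{t\to0}\lambda(t)g\lambda(t)^{-1}\text{ exists}\}.$$

Subscripts on groups denote intersections, as in $U_Q=U\cap Q$ and $V_M=V\cap M$. Then $(L,P_L,M_L,\Sigma_{M_L})$ is a regular datum. Viewed on $Q/V$, it is independent of $T$. Denote its associated objects by $e_L,f_L,H_L,\Theta_L,E_L$.

For $J\in\{G,Q,Q^-,L\}$ put
$$Y_J=\{gU_J\in J/U_J: g^{-1}F(g)\in U_J\cdot FU_J\}\subset G/U,$$
$$X_J=\{gP_J\in J/P_J: g^{-1}F(g)\in P_J\cdot FP_J\}\subset G/P.$$
In $Z=G/P$, let $Z^+,Z^-,Z^0$ be the orbits of the base point under $Q,Q^-,L$. The projection $Q\to L$ gives a retraction $\kappa:Z^+\to Z^0$.

**Lemma 2.2.**

(a) *$Y_J\to X_J$ is an $M_J^F$-torsor of smooth varieties of pure dimension $d_J$. For some $a\ge 0$ we have $d_Q=d_{Q^-}=d_L+a$ and $d_G=d_L+2a$.*

(b) *$Y_Q=Y_G\cap QU/U$. It is closed in $Y_G$, and $X_Q$ is closed in $X_G$.*

(c) *The projections $Y_Q\to Y_L$ and $X_Q\to X_L$ are smooth of relative dimension $a$.*

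(d) *$\overline{Z^+}\cap\overline{Z^-}=Z^0$ and $X_Q\cap Z^0=X_L$. The varieties $X_Q$ and $X_{Q^-}$ meet transversally in $X_G$, along $X_L$.*

*The same statements hold with $Q$ and $Q^-$ exchanged.*

*Proof.* Let $U'\subset U$ be generated by the root groups not in $FU$. The big cell for $FP$ gives
$$U_J\cdot FU_J\cong U'_J\times FU_J,\qquad P_J\cdot FP_J\cong U'_J\times M_J\times FU_J.\tag{2}$$
Thus $U_J\cdot FU_J$ is an affine space with root coordinates. It is closed in $G$, because orbits of unipotent groups on affine varieties are closed.

(a) The Lang map of $J$ is étale. By (2), both varieties are smooth, and $d_J$ is the number of roots of $J$ lying in $FU$ but not in $U$. Lang's theorem for $M_J$ gives the torsor property.

Let $a$ be the number of roots of $V$ in $FU$ but not in $U$. Since $FV=V$, we have $\dim (V\cap U)=\dim (V\cap FU)$. So $a$ is also the number of roots of $V$ in $U$ but not in $FU$. Changing signs, it is the number of roots of $V^-$ in $FU$ but not in $U$. The dimension formulas follow.

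(b) The variety $U\cdot FU$ is closed and stable under conjugation by $T$. One of its points therefore has a limit under $\lambda$ exactly when each root coordinate does. Hence $Q\cap(U\cdot FU)=U_Q\cdot FU_Q$, which proves the first assertion.

Let $Q'=[L,L]V$. It contains $U_Q\cdot FU_Q$, so Lang's theorem gives
$$Y_Q=Y_G\cap Q^FQ'U/U.$$
The group $Q'$ has no non-trivial characters. By Chevalley's theorem it is the stabilizer of a vector $v$ in a representation of $G$. The orbit $Uv$ is closed, so $UQ'$ and $Q'U$ are closed in $G$. As $Q^F$ is finite, $Y_Q$ is closed in $Y_G$. Its image $X_Q$ under the finite map $Y_G\to X_G$ is closed too.

(c) By (2), the maps $U_Q\cdot FU_Q\to U_L\cdot FU_L$ and $P_Q\cdot FP_Q\to P_L\cdot FP_L$ are smooth. Smoothness passes to their preimages under the étale Lang maps, and then to the quotients.

(d) Embed $Z$ equivariantly in a projective space $\mathbb P(\mathcal V)$, and grade $\mathcal V$ by $\lambda$. Suppose the base point has weight $n$. Then $Z^+\subset\mathbb P(\mathcal V_{\ge n})$ and $Z^-\subset\mathbb P(\mathcal V_{\le n})$. So a point $z$ in both closures lies in $\mathbb P(\mathcal V_n)$.

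The projection $\mathbb P(\mathcal V_{\ge n})\smallsetminus\mathbb P(\mathcal V_{>n})\to\mathbb P(\mathcal V_n)$ fixes $z$ and maps $Z^+$ into the projective variety $Z^0$. Hence $z\in Z^0$. Since $\kappa(X_Q)\subset X_L$, we get $X_Q\cap Z^0=X_L$, and so $X_Q\cap X_{Q^-}=X_L$.

Write a point of $X_L$ as $lP$, with $l\in L$ and $l^{-1}F(l)\in FP_L$. Since $dF=0$, the tangent space of $X_J$ there is the $l$-translate of
$$(\operatorname{Lie}FP_J+\operatorname{Lie}P)/\operatorname{Lie}P.$$
This is the sum of the root spaces of $J$ in $FU$ but not in $U$. Transversality follows. ∎

### 2.3 The operator

Restriction to the closed subvariety $Y_Q$, followed by the trace map of the smooth morphism $Y_Q\to Y_L$, defines
$$\rho_Q:H^{d_G}_c(Y_G,\mathcal O)\longrightarrow H_c^{d_G}(Y_Q,\mathcal O)\longrightarrow H^{d_L}_c(Y_L,\mathcal O).$$
This map is $Q^F\times M_Q^F$-equivariant, so it sends $H$ into $H_L$ by (1). It commutes with isomorphisms of regular data that respect $Q$.

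**Proposition 2.3** (normalization). *We have $\rho_G=\mathrm{id}$. If $Q_1\subset Q$ is another $F$-stable parabolic subgroup containing a maximal torus of $M$, then*
$$\rho_{Q_1}=\rho_{Q_1/V}\circ\rho_Q.$$

*Proof.* Apply Lemma 2.2(b) in $L$ and in $G$. It shows that the preimage of $Y_{Q_1/V}$ under $Y_Q\to Y_L$ is $Y_G\cap Q_1U/U=Y_{Q_1}$. This also holds scheme-theoretically, since the preimage is smooth. Trace maps commute with base change and composition [SGA4, XVIII, 2.9], which gives the formula. ∎

**Theorem 2.4** (invertibility). *The map*
$$H^{V_M}\longrightarrow\operatorname{Ind}_{Q^F}^{G^F}H_L,\qquad h\longmapsto\big(g\mapsto\rho_Q(gh)\big)\tag{3}$$
*is an isomorphism. For every $\Lambda G^F$-module $\pi$, the map $\rho_Q\otimes r$ induces an isomorphism*
$$\Theta(\pi)_{V_M}\xrightarrow{\ \sim\ }\Theta_L(\pi_V).\tag{4}$$

The two sides of (3) are Deligne–Lusztig inductions from $M_L$, along the parabolic subgroups $M_QU$ and $P_LV$. So (3) is an intertwining operator in the sense of §1.3. The existence of an isomorphism between them follows from [BDR]; we need one satisfying Proposition 2.3.

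*Proof.* For an $\mathcal OM^F\bar e$-module $N$, consider the $Q^F$-equivariant map
$$\alpha_N=\rho_Q\otimes r:E(N)\to E_L(N_{V_M}).$$

**Step 1: $\alpha_N$ is surjective for $N=\overline{\mathbb F}_\ell M^F\bar e$.**

Write $X^+,X^-,X^0$ for $X_Q,X_{Q^-},X_L$. Put $d_0=d_L$, so that $d=d_0+2a$. Let $\mathcal F=\mathcal F_N$, and let $\mathcal F^0$ be the local system on $X^0$ attached to the projective module $N_{V_M}$. The projection $r$ gives a map $u:\mathcal F|_{X^+}\to\kappa^*\mathcal F^0$. Consider
$$\alpha':H^d_c(X,\mathcal F)\to H^d_c(X^+,\mathcal F)\xrightarrow{u}H^d_c(X^+,\kappa^*\mathcal F^0)\xrightarrow{\rm tr}H^{d_0}_c(X^0,\mathcal F^0).$$
The map $Y_Q\to X^+\times_{X^0}Y_L$ is a $V_M^F$-torsor. So $\alpha_N=|V_M^F|\,\alpha'$, and this factor is a unit.

By Theorem 2.1(ii) for $L$, the map $H^{d_0}_c(X^0,\mathcal F^0)\to H^{d_0}(X^0,\mathcal F^0)$ is bijective. It thus suffices to show that each $\xi\in H^{d_0}(X^0,\mathcal F^0)$ is the image of some $\alpha'(\eta)$.

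*Construction of $\eta$.* By Howlett–Lehrer for $M$, the map $r:N^{V_M^-}\to N_{V_M}$ is bijective. Its inverse gives a map from the pullback of $\mathcal F^0$ along $X^-\to X^0$ to $\mathcal F|_{X^-}$. Over $X^0$ this map is a section of $u$. Pulling back $\xi$ therefore gives a class
$$\xi^-\in H^{d_0}(X^-,\mathcal F)\quad\text{with}\quad u(\xi^-|_{X^0})=\xi.$$
The subvariety $X^-\subset X$ is smooth and closed of codimension $a$. Let $\gamma\in H^d_{X^-}(X,\mathcal F)$ be the Gysin image of $\xi^-$.

Let $C$ be the closure of $X^-$ in $Z$, so $C\cap X=X^-$. By Theorem 2.1(ii),
$$H^d_{X^-}(X,\mathcal F)=H^d_C(Z,Rj_*\mathcal F)=H^d_C(Z,j_!\mathcal F).$$
Forgetting the support of $\gamma$ gives a class $\eta\in H^d(Z,j_!\mathcal F)=H^d_c(X,\mathcal F)$.

*Computation of $\alpha'(\eta)$.* Let $\mathcal K$ be the extension by zero of $\mathcal F|_{X^+}$ to $\overline{Z^+}$. Since $X^+$ is closed in $X$, there is a restriction map $(j_!\mathcal F)|_{\overline{Z^+}}\to\mathcal K$. By Lemma 2.2(d), $C\cap\overline{Z^+}\subset Z^0$. So $\gamma$ maps to a class
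$$\gamma^+\in H^d_{Z^0}(\overline{Z^+},\mathcal K)=H^d_{Z^0}(Z^+,\mathcal K)=H^d(Z^0,i^!\mathcal K),$$
where $i:Z^0\to Z^+$ is the inclusion. The first equality is excision, as $Z^+$ is open in its closure.

Let $j^0:X^0\to Z^0$ be the inclusion. Adjunction, $u$ and the trace give a morphism of complexes on $Z^0$:
$$t:\ i^!\mathcal K=R\kappa_!\,i_*i^!\mathcal K\longrightarrow R\kappa_!(\mathcal K|_{Z^+})\longrightarrow j^0_!\mathcal F^0[-2a].$$
By construction $\alpha'(\eta)=t(\gamma^+)$. Its image in $H^{d_0}(X^0,\mathcal F^0)$ is obtained by restricting $t$ and $\gamma^+$ to $X^0$.

Near $X^0$, the sheaf $\mathcal K$ is the direct image of $\mathcal F|_{X^+}$ under a closed immersion. Also $X^+\cap Z^0=X^0$. Hence $(i^!\mathcal K)|_{X^0}=i_0^!(\mathcal F|_{X^+})$, where $i_0:X^0\to X^+$ is the inclusion. The restriction of $\gamma^+$ is then the pullback of $\gamma$ to $H^d_{X^0}(X^+,\mathcal F)$.

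By transversality, this pullback is the Gysin image of $\xi^-|_{X^0}$ under $i_0$. Now $i_0$ is a section of the smooth map $X^+\to X^0$, and the cycle class of a section has trace $1$. So $t$ sends this class to $u(\xi^-|_{X^0})=\xi$. This proves Step 1.

**Step 2: from surjectivity to bijectivity.**

Put $R=\bar f_L(-)_V$ on $\mathcal OG^F\bar f$-modules, and $R_M=(-)_{V_M}$ on $\mathcal OM^F\bar e$-modules. By (1), their right adjoints are the Harish-Chandra inductions $I$ and $I_M$, applied to $\bar f_L$-modules and $\bar e_L$-modules respectively. The maps $\alpha_N$ define a transformation
$$\alpha:RE\to E_LR_M,$$
and adjunction gives $\beta:EI_M\to IE_L$. All these functors are exact and commute with direct sums and extension of scalars.

Since $E$ and $E_L$ are equivalences, the adjunctions identify the two maps
$$\operatorname{Hom}(E_LR_MN,E_L\sigma)\xrightarrow{\circ\,\alpha_N}\operatorname{Hom}(REN,E_L\sigma),$$
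$$\operatorname{Hom}(EN,EI_M\sigma)\xrightarrow{\beta_\sigma\circ}\operatorname{Hom}(EN,IE_L\sigma).$$
So over any coefficient ring, $\alpha$ is surjective on all objects exactly when $\beta$ is injective on all objects. Likewise $\alpha$ is invertible exactly when $\beta$ is.

By Step 1 and Nakayama's lemma, $\alpha$ is surjective on $\mathcal OM^F\bar e$, hence on every module. Thus $\beta$ is injective. For finite-dimensional $\sigma$ over $\overline{\mathbb Q}_\ell$, the degree formula shows that the source and target of $\beta_\sigma$ both have dimension $|G^F:M_L^F|_{p'}\dim\sigma$. Hence $\beta$ and $\alpha$ are invertible over $\overline{\mathbb Q}_\ell$.

On $\mathcal OM^F\bar e$, the map $\alpha$ is therefore a surjection between free $\mathcal O$-modules of equal finite rank, so it is bijective. By free presentations, $\alpha$ is invertible on all modules. Hence so is $\beta$.

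For $\sigma=\mathcal OM_L^F\bar e_L$ we have $EI_M\sigma=(H\otimes\sigma)^{M_Q^F}\cong H^{V_M}$ and $E_L\sigma\cong H_L$. Under these identifications $\beta_\sigma$ is (3).

Finally, tensor (3) with $\pi$, take $G^F$-invariants, and evaluate at $1$:
$$\Theta(\pi)^{V_M}\cong(\operatorname{Ind}_{Q^F}^{G^F}H_L\otimes\pi)^{G^F}\cong(H_L\otimes\pi)^{Q^F}\cong(H_L\otimes\pi_V)^{L^F}.$$
The composite is $\rho_Q\otimes r$. This proves (4). ∎

## 3. Proof of Theorem A

We return to the notation of §1.2. We use standard Bruhat–Tits theory [KP].

### 3.1 Systems on the building

Let $\breve{\mathcal B}$ be the enlarged building of $\mathbf G_{\breve K}$, and put $\mathcal B=\breve{\mathcal B}^F$. For $x\in\mathcal B$, let $\breve G_x$ be the parahoric subgroup and $\breve G_x^+$ its pro-unipotent radical. Their $F$-fixed points are $G_x$ and $G_x^+$. The quotient $\mathsf G_x=\breve G_x/\breve G_x^+$ is connected reductive, and $\mathsf G_x^F=G_x/G_x^+$. The Lang map is surjective on every $F$-stable parahoric subgroup over $\breve K$.

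Write $x\le y$ if $x$ lies in the closure of the facet of $y$. Then $\mathsf Q_{xy}=\breve G_y/\breve G_x^+$ is an $F$-stable parabolic subgroup of $\mathsf G_x$, with reductive quotient $\mathsf G_y$.

A *system* consists of:

- $\Lambda$-modules $A_x$ for $x\in\mathcal B$, with an action $g:A_x\to A_{gx}$ of $G$ such that $G_x^+$ acts trivially on $A_x$;
- a $G$-equivariant family of maps $r_{yx}:A_x\to A_y$ for $x\le y$, with $r_{xx}=1$ and $r_{zy}r_{yx}=r_{zx}$, inducing isomorphisms $(A_x)_{G_y^+}\cong A_y$.

**Theorem 3.1** (Lanard [La2], building on Meyer–Solleveld and Wang). *The functor $\pi\mapsto(\pi_{G_x^+})_x$ is an equivalence from $\operatorname{Rep}^0_\Lambda(G)$ to the category of systems.*

This is the main theorem of [La2] for the averaging idempotents of the groups $G_x^+$, which are consistent by [MS]. It is stated there with inclusions $A_y\to A_x$. These are the inverses of the isomorphisms $r_{yx}:A_x^{G_y^+}\to A_y$. Modules at points of the same facet are identified by $r$.

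Say that a label $(\mathbf S,s)$ *passes through* $x$ if the apartment of $\mathbf S$ contains $x$. Then $\mathbf S$ reduces to a maximal torus $\mathsf S\subset\mathsf G_x$ with the same cocharacters. This gives a label $(\mathsf S,s)$ of $\mathsf G_x$, compatibly with $F$.

The group $\breve G_x$ is transitive on apartments containing $x$. The normalizer of $\mathbf S$ in $\breve G_x$ induces the Weyl group of $\mathsf G_x$ on $X_*(\mathbf S)$. Hence:

**(B)** *Reduction is a bijection from $\breve G_x$-orbits of labels through $x$ to $\mathsf G_x$-orbits of labels of $\mathsf G_x$.*

Let $\phi_x$ be the set of reductions of the labels in $\phi$ through $x$. Let $e_{\phi,x}\in\mathcal O\mathsf G_x^F$ be its idempotent. By (B), as $\phi$ varies these idempotents are orthogonal with sum $1$.

For $x\le y$, an apartment through $y$ shows that $\phi_y=(\phi_x)_{\mathsf G_y}$. By (1), the idempotents commute with the maps $r_{yx}$, so they decompose every system. By definition, $\operatorname{Rep}_\Lambda^\phi(G)$ corresponds to the *$\phi$-systems*, those with $e_{\phi,x}A_x=A_x$ for all $x$.

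### 3.2 The regular data

For $\mu\in\breve G/\breve M$, let $\breve{\mathcal B}_\mu$ be the union of the apartments of the maximal $\breve K$-split tori of $\mathbf M_\mu$. It is a copy of the enlarged building of $\mathbf M_\mu$ over $\breve K$. At a point $x$ of it, the parahoric subgroup of $\breve M_\mu$ is $\breve M_\mu\cap\breve G_x$, with radical $\breve M_\mu\cap\breve G_x^+$ (see [HR, Lemma 4.1.1]).

For $\mu\in\mathcal M$, put $\mathcal B_\mu=\breve{\mathcal B}_\mu\cap\mathcal B$. This is the enlarged building of $M_\mu$. For $x\in\mathcal B_\mu$, reduction gives
$$\mathfrak d_{\mu,x}=\big(\mathsf G_x,\ \mathsf P_{\mu,x},\ \mathsf M_{\mu,x},\ (\psi_\mu)_x\big).$$
Here the parabolic and Levi subgroups are defined by the reduction of a cocharacter defining $(\mathbf P_\mu,\mathbf M_\mu)$.

This is a regular datum. Indeed, $(*)$ gives
$$\phi=\coprod_{\mu\in\breve G/\breve M}\psi_\mu.\tag{5}$$
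Suppose $g\in\mathsf G_x$ carries one element of $(\psi_\mu)_x$ to another. Modifying $g$ by $\mathsf M_{\mu,x}$, we may assume they are the reductions of $(\mathbf S,s)$ and $(\mathbf S,s')$ in $\psi_\mu$. Modulo $\mathsf S$, the element $g$ lifts to $n\in\breve G_x$ normalizing $\mathbf S$, with $ns=s'$. By (5), $n\in\breve M_\mu$. This proves (R).

Write $e_{\mu,x},f_{\mu,x},H_{\mu,x}$ for the objects attached to $\mathfrak d_{\mu,x}$. There are two kinds of maps between these modules.

- Conjugation by $g\in G$ is an isomorphism $\mathfrak d_{\mu,x}\to\mathfrak d_{g\mu,gx}$. It induces $c_g:H_{\mu,x}\to H_{g\mu,gx}$.
- If $x\le y$ and $y\in\mathcal B_\mu$, then $x\in\mathcal B_\mu$. An apartment of $\mathbf M_\mu$ through $y$ shows that $\mathfrak d_{\mu,y}$ is obtained from $\mathfrak d_{\mu,x}$ and $\mathsf Q_{xy}$ as in §2.2. This gives $\rho_{yx}:H_{\mu,x}\to H_{\mu,y}$.

Functoriality and Proposition 2.3 give
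$$c_gc_h=c_{gh},\qquad c_g\rho_{yx}=\rho_{gy,gx}c_g,\qquad\rho_{zy}\rho_{yx}=\rho_{zx}.\tag{6}$$

Put $\mathcal M_x=\{\mu\in\mathcal M:x\in\mathcal B_\mu\}$. The stabilizer in $G_x$ of $\mu\in\mathcal M_x$ is the parahoric subgroup $M_{\mu,x}$.

**Lemma 3.2.** *There is an orthogonal decomposition*
$$e_{\phi,x}=\sum_{\mu\in G_x\backslash\mathcal M_x}f_{\mu,x}.$$

*Proof.* Consider the $\breve G_x$-orbits on $\{\mu\in\breve G/\breve M:x\in\breve{\mathcal B}_\mu\}$. By (B) and (5), $\phi_x$ is the disjoint union of the sets $\mathsf G_x\cdot(\psi_\mu)_x$, one for each orbit. If an orbit is not $F$-stable, its set contains no $F$-fixed label and contributes zero.

An $F$-stable orbit has a fixed point $\mu$, by Lang's theorem for $\breve G_x$. Its fixed points form a single $G_x$-orbit, by Lang's theorem for the parahoric stabilizer $\breve M_\mu\cap\breve G_x$. ∎

### 3.3 Gluing

An *$\mathcal M$-system* consists of:

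- $\Lambda$-modules $N_{\mu,x}$ for $\mu\in\mathcal M$ and $x\in\mathcal B_\mu$, with an action $g:N_{\mu,x}\to N_{g\mu,gx}$ of $G$ such that $M_{\mu,x}$ acts on $N_{\mu,x}$ through $\Lambda\mathsf M_{\mu,x}^Fe_{\mu,x}$;
- an equivariant, transitive family of maps $r_{yx}:N_{\mu,x}\to N_{\mu,y}$ for $x\le y$ in $\mathcal B_\mu$, with $r_{xx}=1$, inducing isomorphisms $(N_{\mu,x})_{M_{\mu,y}^+}\cong N_{\mu,y}$.

Here $\le$ still refers to the facets of $G$. For a $\phi$-system $A$, define
$$\Theta(A)_{\mu,x}=(H_{\mu,x}\otimes A_x)^{\mathsf G_x^F},\tag{7}$$
with action $c_g\otimes g$ and transition maps $\rho_{yx}\otimes r_{yx}$.

For $m\in M_{\mu,x}$, the map $c_m$ is the action of $(m,m)\in\mathsf G_x^F\times\mathsf M_{\mu,x}^F$. So on the invariants (7), $c_m\otimes m$ is the action of $(1,m)$ used in Theorem 2.1. With (6) and (4), this shows that $\Theta(A)$ is an $\mathcal M$-system.

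**Proposition 3.3.** *The functor $\Theta$ is an equivalence from $\phi$-systems to $\mathcal M$-systems.*

*Proof.* Let $\mathcal C_x=\operatorname{Mod}(\Lambda\mathsf G_x^Fe_{\phi,x})$. Let $\mathcal D_x$ be the category of $G_x$-equivariant families $(N_\mu)_{\mu\in\mathcal M_x}$ in which each stabilizer $M_{\mu,x}$ acts through $\Lambda\mathsf M_{\mu,x}^Fe_{\mu,x}$. Then
$$\mathcal D_x\simeq\prod_{\mu\in G_x\backslash\mathcal M_x}\operatorname{Mod}(\Lambda\mathsf M_{\mu,x}^Fe_{\mu,x}).$$
By Lemma 3.2 and Theorem 2.1, formula (7) gives an equivalence $\Theta_x:\mathcal C_x\to\mathcal D_x$.

Take arbitrary objects $A_x\in\mathcal C_x$, and put $N_{\bullet,x}=\Theta_xA_x$. There are two bijections.

(i) For $g\in G$, call a map $u$ *$g$-semilinear* if $uh=(ghg^{-1})u$ for $h\in G_x$. By transport of structure and full faithfulness of $\Theta_{gx}$, the rule $u\mapsto c_g\otimes u$ is a bijection from $g$-semilinear maps $A_x\to A_{gx}$ to $g$-semilinear families $N_{\mu,x}\to N_{g\mu,gx}$.

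(ii) Let $x\le y$. Then $(A_x)_{G_y^+}\in\mathcal C_y$. By (4) and (6), the maps $\rho_{yx}\otimes r$ form an isomorphism in $\mathcal D_y$:
$$\big((N_{\mu,x})_{M_{\mu,y}^+}\big)_{\mu\in\mathcal M_y}\ \cong\ \Theta_y\big((A_x)_{G_y^+}\big).$$
So $u\mapsto\rho_{yx}\otimes u$ is a bijection from $G_y$-maps $A_x\to A_y$ to $G_y$-equivariant families $(N_{\mu,x}\to N_{\mu,y})_{\mu\in\mathcal M_y}$. Moreover, $u$ induces an isomorphism from the coinvariants exactly when every member of the family does.

By (6), these bijections respect composition.

Now let $N$ be an $\mathcal M$-system. Choose $A_x\in\mathcal C_x$ and isomorphisms $\Theta_xA_x\cong N_{\bullet,x}$. By (i) and (ii), the structure maps of $N$ come from unique maps $g:A_x\to A_{gx}$ and $r_{yx}:A_x\to A_y$. For $g\in G_x$, uniqueness shows that this is the given action on $A_x$. Uniqueness also gives the action, equivariance and transitivity identities, and (ii) gives the coinvariants condition. So $A$ is a $\phi$-system with $\Theta(A)\cong N$.

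Similarly, a morphism $\Theta(A)\to\Theta(A')$ comes from unique maps $A_x\to A'_x$. They commute with the structure maps, by injectivity in (i) and (ii). ∎

**Proposition 3.4.** *The category of $\mathcal M$-systems is equivalent to $\prod_{\mu\in G\backslash\mathcal M}\operatorname{Rep}_\Lambda^{\psi_\mu}(M_\mu)$.*

*Proof.* An $\mathcal M$-system amounts to an $M_\mu$-equivariant family $(N_x,r_{yx})$ on $\mathcal B_\mu$ for each orbit representative $\mu$. Let $\preceq$ be the facet relation for $M_\mu$, so that $x\le y$ implies $x\preceq y$. Such a family differs from a $\psi_\mu$-system only in that $r_{yx}$ is given for $x\le y$ rather than for $x\preceq y$. By Theorem 3.1, it suffices to extend these maps uniquely and functorially.

Let $\mathfrak f$ be an $M_\mu$-facet. For $x\le y$ in $\mathfrak f$ we have $M_{\mu,x}^+=M_{\mu,y}^+$, so $r_{yx}$ is invertible. Each set $\{y:x\le y\}$ is open, so these maps define a local system on $\mathfrak f$. As $\mathfrak f$ is convex, they extend uniquely to transitive isomorphisms $\tau_{yx}$ for all $x,y\in\mathfrak f$.

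For $x\preceq y$, choose $y'\ge x$ in the $M_\mu$-facet of $y$, and set
$$r_{yx}=\tau_{yy'}\,r_{y'x}.$$
This formula is forced. The possible $y'$ form a non-empty convex set, as one sees in an apartment. The right side is locally constant in $y'$, hence independent of it.

For $y,y'$ in the same $M_\mu$-facet and $y\preceq z$, we have $r_{zy}\tau_{yy'}=r_{zy'}$. It suffices to check this when $y\le y'$, and then one auxiliary point $z'\ge y'$ computes both sides. Transitivity for $x\preceq y\preceq z$ follows by choosing $x\le y'\le z'$ in the respective facets. Equivariance, functoriality and the coinvariants condition follow from the formula. ∎

Theorem A follows from Theorem 3.1 and Propositions 3.3 and 3.4. Its last assertion is formula (7). ∎

## 4. Proofs of the corollaries

**Lemma 4.1.** *Let $\mathbf M$ split over $\breve K$, and let $\psi$ be a parameter whose labels are trivial on all coroots. Then twisting by a character of $M$ gives an equivalence $\operatorname{Rep}^1_\Lambda(M)\simeq\operatorname{Rep}^\psi_\Lambda(M)$.*

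*Proof.* The labels of $\psi$ all come from one character $s$ of $\pi_1(\mathbf M)$, with $s({}^F\lambda)^q=s(\lambda)$. Choose a $z$-extension
$$1\to\mathbf Z\to\tilde{\mathbf M}\to\mathbf M\to1,$$
with $\mathbf Z$ an unramified induced torus and $\tilde{\mathbf M}_{\rm der}$ simply connected. The torus $\mathbf C=\tilde{\mathbf M}/\tilde{\mathbf M}_{\rm der}$ is unramified, and $X_*(\mathbf C)=\pi_1(\tilde{\mathbf M})$. So $s$ defines a character $\theta:\mathbf C(\mathbb F_q)\to\mathcal O^\times$ of order prime to $p\ell$.

A uniformizer gives a splitting $C=\mathbf C(\mathfrak o_K)\times X_*(\mathbf C)^F$, functorial in the unramified torus. Inflate $\theta$ to the first factor and extend it trivially on the second. The result is trivial on the image of $Z$, because $s$ kills $X_*(\mathbf Z)$. It therefore defines a character $\chi$ of $M=\tilde M/Z$.

The maps $\tilde M_x\to M_x$ and $\tilde M_x^+\to M_x^+$ are surjective. So $\chi$ gives a character of $\mathsf M_x^F$ of order prime to $p$. Its restriction to each $F$-stable maximal torus has label $s$. By the Deligne–Lusztig character formula, $\chi\otimes R_{\mathsf T}(\theta')=R_{\mathsf T}(\chi\theta')$. Twisting by $\chi$ thus carries $e_{1,x}$-modules exactly to $e_{\psi,x}$-modules. ∎

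*Proof of Corollary B.* Some $e_{\phi,x}$ is non-zero. By (B) and Lang's theorem for $\breve G_x$, the parameter $\phi$ contains an $F$-fixed label $(\mathbf S,s)$. Let $W_s$ be the stabilizer of $s$ in the Weyl group of $\mathbf S$ over $\breve K$.

Let $\mathbf M$ be the centralizer of the subtorus with cocharacter lattice $X_*(\mathbf S)^{W_s}$. It is $F$-stable, hence defined over $K$. It is the smallest Levi subgroup over $\breve K$ containing the stabilizer of $(\mathbf S,s)$. So $\psi=\breve M\cdot(\mathbf S,s)$ satisfies $(*)$, and all its conjugates $\psi_\mu$ are quasi-isolated. Theorem A gives part 1.

In part 2, $W_s$ is the Weyl group of the Levi subgroup $C_{\hat G}(s)$. Hence $\hat M=C_{\hat G}(s)$, and $s$ is trivial on the coroots of $\mathbf M$. Apply Lemma 4.1 to each $\mathbf M_\mu$. ∎

For the examples following Corollary B, $\hat G$ has type A and simply connected derived group. All its semisimple centralizers are therefore Levi subgroups.

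*Proof of Corollary C.* By [Ch], each block is equivalent to a depth-zero block of a product of groups of the same kind. Such a block lies in the category attached to one parameter for each factor.

For a single factor, Corollary B(2) applies. Each twisted Levi subgroup that occurs is the unit group of a semisimple subalgebra, hence is a product of groups $\mathrm{GL}_{m_i}(D_i)$.

The factors can be treated in turn. Indeed, a linear equivalence transports a commuting action of another group. It preserves smoothness and the parameter of that action, because both are expressed by invariant subobjects, their sums, and idempotents. ∎
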